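\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\Sph{\mathbb{S}^{N-1}}
\def\1{\mathbf{1}}
\def\A{\mathcal{A}}
\def\ee{\mathrm{e}}
\let\e=\varepsilon
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{\bf Failure of stochastic homogenization\\ for the combustion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Consider the combustion equation
\[
\partial_t u=\Delta u+a(x,\omega)f(u),\quad t>0,\ x\in\R^N,
\]
where $f$ is of ignition type and $a$ is a stationary ergodic random field lying between two positive constants. Does a flame that starts from a half-space have an asymptotic speed? Homogenization of the equation requires a positive answer. Such an answer is available in dimension one, in periodic media and, for $N\le3$, when $a$ is isotropic or has a finite range of dependence. We show that the answer is negative in general. For every $N\ge3$ and every ignition nonlinearity, we construct a smooth stationary ergodic coefficient for which, almost surely, no front speed exists in an open set of directions. The flame is alternately slow and fast along a deterministic sequence of times, and the ratio of the two speeds can be made arbitrarily large. The construction also yields monostable and bistable counterexamples. The proof uses, at two different scales, a finite speed of propagation estimate, in a form modelled on the retracting supersolutions of Hamel and Rossi.
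\end{abstract}


\section{Introduction}\label{sec:intro}

This paper deals with the propagation of fronts for the equation
\begin{equation}\label{comb}
\partial_t u=\Delta u+a(x,\omega)f(u),\quad t>0,\ x\in\R^N,
\end{equation}
which models the temperature of a burning random medium. The function $f$ is Lipschitz continuous on $[0,1]$ and of {\em ignition type}: for some $\theta\in(0,1)$,
\begin{equation}\label{ign}
f=0\ \text{ on }[0,\theta]\cup\{1\},\qquad f>0\ \text{ in }(\theta,1).
\end{equation}
The parameter $\omega$ ranges over a probability space $(\Omega,\mathcal F,\P)$. The coefficient $a$ lies between two positive constants and is {\em stationary ergodic}. This means that $a(x+y,\omega)=a(x,T_y\omega)$, where $(T_y)_{y\in\R^N}$ is a group of measure-preserving maps of $\Omega$ whose invariant events have probability $0$ or $1$.

All initial data $u_0$ will be measurable with values in $[0,1]$, and all coefficients will be smooth in $x$. The Cauchy problem then has a unique solution with values in $[0,1]$, which is classical for $t>0$, and the comparison principle holds.

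One says that \eqref{comb} {\em homogenizes} if, on large scales of space and time, the burnt region $\{u\approx1\}$ moves with a deterministic normal velocity that depends only on the normal direction. The simplest test is a flat flame. For $e\in\Sph$, let $u_e$ be the solution with initial datum $\1_{\{x\cdot e\le0\}}$. A number $c^*(e)$ is called the {\em front speed} in the direction $e$ if
\begin{equation}\label{speed}
\lim_{t\to+\infty}u_e(t,tx)=
\begin{cases}1&\text{if }x\cdot e<c^*(e),\\ 0&\text{if }x\cdot e>c^*(e).\end{cases}
\end{equation}
Homogenization implies that front speeds exist in all directions, and the effective Hamiltonian is then $H(p)=c^*(p/|p|)|p|$. Our purpose is to decide whether stationarity and ergodicity are enough for this.

Here is what is known, usually under the further condition that $f$ is nonincreasing near~$1$. In dimension one, front speeds exist in every stationary ergodic medium \cite{NR,Z1}. In periodic media they exist in every dimension and are the speeds of the pulsating fronts of \cite{X,BH}; see \cite{LZ,R}, and \cite{GHR} for general unbounded initial supports. For random media in dimensions $N\le3$, Lin and Zlato\v s \cite{LZ} proved that large compactly supported data spread with a deterministic convex shape, the Wulff shape. They obtained homogenization when this shape has no corners, in particular when the law of the medium is isotropic. Zhang and Zlato\v s \cite{ZZ1,ZZ2} dispensed with isotropy for media with a finite range of dependence and for certain uniform limits of such media. Under additional hypotheses they also treated $N\ge4$. These works leave open the case of a general stationary ergodic medium and, to our knowledge, it has remained open since.

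Two neighbouring theories suggest opposite answers. For Fisher-KPP reactions, ergodicity is sufficient in every dimension, see \cite{GF,LS,Z2}. For Hamilton-Jacobi equations with a non-convex Hamiltonian it is not, by the counterexample of Ziliotto \cite{Zi} and its extensions \cite{FS,FFZ}. In those examples the lack of convexity is written into the equation, whereas \eqref{comb} contains no gradient term. We will see that a scalar coefficient $a$ can nevertheless produce the same effect.


\section{Statement of the main results}\label{sec:results}

We write $\ee_1,\dots,\ee_N$ for the canonical basis of $\R^N$, $B_r(x)$ for the open ball of center $x$ and radius $r$, and
\[
B_r:=B_r(0),\qquad Q_R(x):=x+[-R,R]^N,\qquad \nu:=\frac{\ee_1+\ee_2}{\sqrt2}.
\]
A coefficient is called {\em smooth} if it is of class $C^\infty$ in $x$ and if it is bounded, together with each of its derivatives, uniformly in $(x,\omega)$.

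\begin{theorem}\label{thm:main}
Let $N\ge3$ and let $f$ satisfy \eqref{ign}. There exist a smooth stationary ergodic coefficient $a\ge1$ and nonempty open sets $\mathcal E\subset\Sph$ and $\mathcal O\subset\R^N$ such that, almost surely,
\[
\liminf_{t\to+\infty}u_e(t,tx)=0\quad\text{and}\quad\limsup_{t\to+\infty}u_e(t,tx)=1
\qquad\text{for all }e\in\mathcal E,\ x\in\mathcal O.
\]
The same holds for the expectation of $u_e(t,tx)$. Hence, almost surely, there is no front speed in any direction of $\mathcal E$, and \eqref{comb} homogenizes neither almost surely nor in probability.
\end{theorem}

No blocking is involved here, since the flame is at least as fast as in the homogeneous medium $a\equiv1$. Moreover, if $N=3$ and $f$ is nonincreasing near $1$, the medium has a deterministic Wulff shape by \cite{LZ}. Thus large compactly supported data have an asymptotic speed along every ray, while some flat flames have none. In particular, the additional assumptions made in \cite{LZ,ZZ1,ZZ2} cannot simply be removed.

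Theorem~\ref{thm:main} is a special case of a result on the equation
\begin{equation}\label{gen}
\partial_t u=\Delta u+f_0(u)+g(x,\omega)f(u),\quad t>0,\ x\in\R^N,
\end{equation}
with $g\ge0$. The function $f_0$ is Lipschitz continuous on $[0,1]$, vanishes at $0$ and $1$, and has the following {\em invasion property}: there are $h_*\in(0,1)$ and $\rho_*,c_*>0$ such that
\begin{equation}\label{inv}
\partial_tv=\Delta v+f_0(v),\quad v(0,\cdot)=h_*\1_{B_{\rho_*}}
\quad\Longrightarrow\quad\lim_{t\to+\infty}\,\min_{|x|\le c_*t}v(t,x)=1.
\end{equation}
By the results of Aronson and Weinberger \cite{AW}, property \eqref{inv} holds if $f_0$ is of ignition type, if $f_0>0$ in $(0,1)$, or if $f_0(s)=s(1-s)(s-\theta)$ with $\theta<1/2$. Apart from standard parabolic theory, this is the only outside result that we use.

\begin{theorem}\label{thm:general}
Let $N\ge3$ and $\Lambda>1$, and assume \eqref{ign} and \eqref{inv}. There exist a smooth stationary ergodic coefficient $g\ge0$, constants $c_1,\delta>0$, an open neighbourhood $\mathcal O$ of the segment $\{s\nu:c_1\le s\le\Lambda c_1\}$ and a deterministic sequence $t_n\to+\infty$ such that the following holds almost surely. If $u$ solves \eqref{gen} and
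\begin{equation}\label{data}
\1_{\{x\cdot\nu\le-\delta|x|-R_0\}}\le u_0\le\1_{\{x\cdot\nu\le\delta|x|+R_0\}}\quad\text{for some }R_0\ge0,
\end{equation}
then, locally uniformly in $x\in\mathcal O$,
\[
\lim_{n\to+\infty}u(t_{2n},t_{2n}x)=0\quad\text{and}\quad\lim_{n\to+\infty}u(t_{2n+1},t_{2n+1}x)=1.
\]
\end{theorem}

With $f_0(s)=s(1-s)$, the total reaction in \eqref{gen} is monostable and equals the logistic one for $s\le\theta$. So the KPP condition in \cite{Z2} cannot be weakened to monostability. With $f_0(s)=s(1-s)(s-\theta)$, $\theta<1/2$, and $f=\max(f_0,0)$, one gets a bistable counterexample whose zeros do not depend on $x$.

The random medium is obtained by erasing pieces of a periodic one, in which diagonal flames are much faster than flames normal to $\ee_1$ or $\ee_2$.

\begin{proposition}\label{pro:periodic}
Under the assumptions of Theorem~$\ref{thm:general}$, there are a smooth periodic coefficient $g\ge0$ and $c_1>0$ such that the solutions $u_e$ of \eqref{gen} with data $\1_{\{x\cdot e\le0\}}$ satisfy, as $t\to+\infty$,
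\[
\sup_{x_i\ge c_1t}u_{\ee_i}(t,x)\to0\quad(i=1,2),\qquad\inf_{x\cdot\nu\le\Lambda c_1t}u_\nu(t,x)\to1.
\]
\end{proposition}

When the front speeds exist and $\Lambda>\sqrt2$, this gives $H(\ee_1+\ee_2)>H(\ee_1)+H(\ee_2)$. We do not claim that non-convexity in periodic media is new in itself: compare the speeds found in \cite{CLM} for flames with high activation energy, and in \cite{DG} for bistable equations. What matters here is that the fast mode lives in a single two-dimensional layer and is destroyed by a single thin cut.

The mechanism is as follows. The reaction is very strong on a family of disjoint {\em cells} indexed by $k\in\Z^N$, and weak elsewhere. A cell contains two unit balls, its {\em heaters}, joined by a thin wire. The wire transmits the flame almost instantly but has almost no capacity. The cell $k$ passes between a heater of the cell $k-\ee_1$ and a heater of the cell $k-\ee_2$. Since $N\ge3$, the distances can be tuned so that two hot heaters ignite it while one does not. This is the rule of oriented bootstrap percolation \cite{S}; see \cite{GG} for the large-scale behaviour of threshold rules in general. We then lay plates of cells and plates of missing cells at widely separated scales, the larger plates overwriting the smaller ones. This last device is adapted from Ziliotto \cite{Zi}.

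The main point is to prove that one hot heater is still insufficient when infinitely many cells are burning. For this we localize by a finite speed of propagation estimate, in a form modelled on a step of Hamel and Rossi \cite{HR} in their proof of asymptotic one-dimensional symmetry for the Fisher-KPP equation. They truncate the initial support at a distance that depends on the time of observation, and bound the effect of the discarded part by a retracting supersolution made of finitely many planar fronts. The truncated problem is then open to an argument that fails for the original one. In \cite{HR} that argument is a reflection. Here we truncate the medium as well as the datum, and we do so twice. At the scale of a cell, the truncation leaves one heater, and we compare the solution with a Newtonian potential. At the scale $t_n$, it leaves one cut, and we compare the solution with a V-shaped front. The subadditivity of KPP reactions used in \cite{HR} is replaced by the fact that $f(u)$ vanishes on the cells that are still cold.

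\medskip
\noindent{\bf Outline of the paper.} Section~\ref{sec:trunc} contains the truncation estimates. In Section~\ref{sec:cells} we build the cells, establish the fast and the slow regimes, and prove Proposition~\ref{pro:periodic}. The two theorems are proved in Section~\ref{sec:random}. Section~\ref{sec:open} discusses bounded initial sets and the questions that remain, among them the case $N=2$.


\section{Approximation by truncation}\label{sec:trunc}

It is convenient to work with the equation
\begin{equation}\label{eq}
\partial_t u=\Delta u+\lambda f_0(u)+g(x)f(u),\quad t>0,\ x\in\R^N,
\end{equation}
where $\lambda>0$. If $u$ solves \eqref{eq}, then $u(t/\lambda,x/\sqrt\lambda)$ solves \eqref{gen} with the coefficient $\lambda^{-1}g(x/\sqrt\lambda)$. This change of variables multiplies all speeds by the same factor and preserves the class of data \eqref{data}. It is therefore enough to prove Theorem~\ref{thm:general} and Proposition~\ref{pro:periodic} for \eqref{eq}, with a value of $\lambda$ of our choice.

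The first lemma is a linear version of the retracting supersolutions of \cite{HR}.

\begin{lemma}\label{lem:retract}
Let $L\ge0$, $R>0$ and $s<t$. Let $z\le1$ be continuous in $[s,t]\times Q_R(x_0)$, with $z(s,\cdot)\le0$. Assume that, off the parabolic boundary, $z$ is of class $C^{1,2}$ and satisfies $\partial_tz\le\Delta z+Lz$ in the set $\{z>0\}$. Then
\[
z(t,x_0)\le2N e^{(L+1)(t-s)-R}.
\]
\end{lemma}

\begin{proof}
We may take $x_0=0$. The sum of $2N$ planar waves
\[
\overline z(t',x):=\sum_{i=1}^N\big(e^{x_i}+e^{-x_i}\big)\,e^{(L+1)(t'-s)-R}
\]
is positive, solves $\partial_t\overline z=\Delta\overline z+L\overline z$, and is at least $1$ on $[s,t]\times\partial Q_R(0)$. Suppose that $w:=e^{-(L+1)t'}(z-\overline z)$ has a positive maximum. This maximum is attained off the parabolic boundary, at a point where $z>0$. At that point $0\le\partial_tw-\Delta w\le-w<0$, which is absurd. Hence $z\le\overline z$.
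\end{proof}

In the sequel $e^{t\Delta}$ denotes the heat semigroup in $\R^N$.

\begin{lemma}\label{lem:trunc}
Let $u$ and $\tilde u$ solve \eqref{eq} with smooth coefficients $g,\tilde g:\R^N\to[0,M]$ and data $u_0,\tilde u_0$, and set $L:=\lambda\Lip f_0+M\Lip f$. If $g\le\tilde g$ and $u_0=\tilde u_0$ in $Q_{R+1}(x_0)$, then
\[
u(t,x_0)\le\tilde u(t,x_0)+2Ne^{(L+1)t-R}\quad\text{for all }t>0.
\]
\end{lemma}

\begin{proof}
Let $z:=u-\tilde u$. By Duhamel's formula, $z(t,\cdot)=e^{t\Delta}(u_0-\tilde u_0)+O(t)$, which tends to $0$ uniformly in $Q_R(x_0)$ as $t\to0^+$. Since $f\ge0$, we have in this cube
\[
\partial_tz-\Delta z\le\lambda\big(f_0(u)-f_0(\tilde u)\big)+\tilde g\big(f(u)-f(\tilde u)\big)\le L|z|.
\]
Lemma~\ref{lem:retract} gives the result.
\end{proof}


\section{Fast and slow propagation in a network of cells}\label{sec:cells}

From now on $N\ge3$, $\Lambda>1$, $f$ and $f_0$ are fixed. This section is deterministic. The medium is defined in Section~\ref{sec41}, and the lower and upper bounds are proved in Sections~\ref{sec42} and~\ref{sec43}.

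\subsection{Construction of the cells}\label{sec41}

Each constant below depends only on the data and on the constants chosen before it.

\medskip
\noindent{\it The distance to the heaters.} We fix $d>1$ such that
\begin{equation}\label{defd}
d^{2-N}<\theta<\frac{2d^{2-N}}{1+(2d-1)^{2-N}}.
\end{equation}
The second inequality holds for $d=\theta^{-1/(N-2)}>1$, so any slightly larger value will do. Put
\[
\Phi(x):=\frac{\min(1,|x-d\ee_3|^{2-N})+\min(1,|x+d\ee_3|^{2-N})}{1+(2d-1)^{2-N}}.
\]
This function is positive and continuous. It is harmonic outside the two balls $\overline{B_1(\pm d\ee_3)}$ and at most $1$ on them, and $\Phi(0)>\theta$. As $\Phi$ tends to $0$ at infinity, $e^{t\Delta}\Phi\to0$ uniformly as $t\to+\infty$. We can thus fix $h_0\in(\theta,1)$, $h\in(\max(h_0,h_*),1)$, $\tau_0>0$ and $r_0,\e_0\in(0,1)$ such that
\begin{equation}\label{two}
h\,e^{-\e_0\tau_0}\big(\Phi-e^{\tau_0\Delta}\Phi\big)\ge h_0\quad\text{in }B_{r_0}.
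\end{equation}

\medskip
\noindent{\it The time scales and the background reaction.} The fast and the slow time steps are
\[
\tau_1:=\tau_0+1\quad\text{and}\quad\tau:=20\Lambda\tau_1.
\]
Choose $\e\in(0,\e_0]$ with $e^{2\e\tau}d^{2-N}<\theta$, and then $\lambda>0$ with
\begin{equation}\label{weak}
\lambda|f_0(s)|\le\e s\quad\text{for }s\in[0,1].
\end{equation}
By \eqref{inv}, scaling and comparison, there are $\rho\ge d+1$ and $c_0>0$ such that the solution $v$ of $\partial_tv=\Delta v+\lambda f_0(v)$ with datum $h\1_{B_\rho}$ satisfies
\begin{equation}\label{v}
\lim_{t\to+\infty}\,\min_{|x|\le c_0t}v(t,x)=1.
\end{equation}

\medskip
\noindent{\it The period.} Let $b:=\rho+1$. Take $D\ge\max(2\tau,20b)$ so large that
\begin{equation}\label{defD}
e^{2\e\tau}\big(d^{2-N}+2e^{-D/2}\big)+2Ne^{4\tau-D/4}<\theta,
\end{equation}
and set $c:=D/\tau\ge2$.

\medskip
\noindent{\it The shape of a cell.} Let $\Gamma$ be the union of the two polygonal lines with successive vertices
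\[
0,\ \ \tfrac D2\ee_1,\ \ \tfrac D2\ee_1+d\ee_3,\ \ D\ee_1+d\ee_3
\qquad\text{and}\qquad
0,\ \ \tfrac D2\ee_2,\ \ \tfrac D2\ee_2-d\ee_3,\ \ D\ee_2-d\ee_3 .
\]
With $q:=\frac D2\ee_1$, define the compact connected sets
\[
S:=\Gamma\cup\overline{B_1(D\ee_1+d\ee_3)}\cup\overline{B_1(D\ee_2-d\ee_3)}\cup\overline{B_\rho(q)},
\qquad S_k:=Dk+S\quad(k\in\Z^N).
\]
We call $S_k$ the {\em cell} $k$. Its {\em wire} is $Dk+\Gamma$, its {\em heaters} are its two unit balls, and its {\em igniter} is its ball of radius $\rho$. The igniter serves only to set the background on fire, through \eqref{v}. Two heaters sit at each vertex $Dj$ of the lattice $D\Z^N$. They are centered at $Dj\pm d\ee_3$ and belong to the cells $j-\ee_1$ and $j-\ee_2$.

\begin{lemma}\label{lem:geom}
The following properties hold for every $k\in\Z^N$.
\begin{enumerate}
\item[$(i)$] If $j\ne k$, then $S_k$ is at distance at least $d-1$ from $S_j$, and at least $d$ from the centers of the heaters of $S_j$.
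\item[$(ii)$] Let $\dist(x_0,S_k)\le1$, and call a set {\em near} if its distance to $Q_{D/4}(x_0)$ is at most~$1$. Then at most $2^N$ cells are near, and no igniter of a cell $j\ne k$ is near. The near heaters, if any, all sit at the same vertex, which is $Dk$, $D(k+\ee_1)$ or $D(k+\ee_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof distances are measured in the norm $|\cdot|_\infty$, which does not exceed the Euclidean norm. The cell $k$ lies within distance $\rho$ of the two lattice edges $[Dk,Dk+D\ee_i]$, $i=1,2$, and different cells correspond to different edges. A point of an edge is at least as far from every other edge as it is from the nearest vertex.

$(i)$ A point of $S_k$ that lies in none of the cubes $Q_{D/4}(Dm)$, $m\in\Z^N$, is therefore at distance at least $D/4-3\rho>d$ from the other cells. So it is enough to look inside the cubes $Q_{D/3}(Dm)$. Such a cube meets exactly three cells. After translation by $-Dm$, their traces are
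\[
\{s\ee_1\}\cup\{s\ee_2\},\qquad\{d\ee_3-s\ee_1\}\cup\overline{B_1(d\ee_3)},\qquad\{-d\ee_3-s\ee_2\}\cup\overline{B_1(-d\ee_3)},
\]
where $s$ ranges over $[0,D/3]$. Comparing third coordinates gives the claim.

$(ii)$ If the cell $j$ is near, each $Dj_i$ lies in a fixed interval of length $3D/2+2b<2D$, which leaves at most $2^N$ choices. The center of the igniter of a cell $j\ne k$ is at distance at least $D/2$ from the edges of $k$, and $D/2>D/4+2b$, so this igniter is not near. If a heater sitting at $Dm$ is near, then $|x_0-Dm|_\infty\le D/4+b<D/2$, which determines $m$. The vertex $Dm$ is then at distance less than $D$ from one of the edges of $k$, so it is an endpoint of that edge.
\end{proof}

\noindent{\it The thickness.} For $r>0$ let $m_r:=\int_0^1(2r+s)^{2-N}ds$. Since $N\ge3$, we have $m_r\to+\infty$ as $r\to0^+$. By \eqref{defD}, we can fix $0<r<\min(r_0,1/2,(d-1)/4)$ such that
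\begin{equation}\label{defr}
\theta_1:=e^{2\e\tau}\big(w_r+2e^{-D/2}\big)+2Ne^{4\tau-D/4}<\theta,
\end{equation}
where
\begin{equation}\label{defw}
w_r:=\Big(\frac{1+2r}{d-2r}\Big)^{N-2}+\frac{2^{N+1}(D+d)}{m_r}\Big(\frac2{d-1}\Big)^{N-2}.
\end{equation}
The sets $K_k:=\{x:\dist(x,S_k)\le2r\}$ are pairwise disjoint by Lemma~\ref{lem:geom}~$(i)$, and
\begin{equation}\label{box}
K_k\subset Dk+[-b,D+b]^N.
\end{equation}
Let $\chi\in C^\infty(\R^N;[0,1])$ be equal to $1$ where $\dist(\cdot,S)\le r$ and to $0$ outside $K_0$. To each set $\A\subset\Z^N$ we associate the smooth coefficient
\begin{equation}\label{gA}
g_\A(x):=M\sum_{k\in\A}\chi(x-Dk)\in[0,M].
\end{equation}
The last constant, $M$, is given by Lemma~\ref{lem:wire} below. In the rest of this section, $u$ solves \eqref{eq} with $g=g_\A$.

\subsection{The fast regime}\label{sec42}

We say that the cell $k$ is {\em lit at time $s$} if $u\ge h$ in $[s,+\infty)\times S_k$.

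\begin{lemma}\label{lem:wire}
There is $M\ge1$, independent of $\A$ and $u$, with the following property. If $k\in\A$, $s\ge0$ and $u(s,\cdot)\ge h_0$ in $B_r(Dk)$, then the cell $k$ is lit at time $s+1$.
\end{lemma}

\begin{proof}
We may assume that $k=0$ and $s=0$.

\medskip
\noindent{\it Step 1: the flame runs through the cell.} We use a compactly supported subsolution of the kind considered in \cite{AW}. Extend $f$ by $0$ outside $[0,1]$ and, for $\kappa\ge0$, let $\psi_\kappa$ solve
\[
\psi''+2\kappa\psi'+f(\psi)-\kappa\psi=0,\qquad\psi(0)=h_0,\quad\psi'(0)=0.
\]
The function $\psi_0$ is concave and $\psi_0''(0)<0$. Hence $\psi_0'<0$ in $(0,+\infty)$ and $\psi_0$ changes sign. Moreover $\psi_\kappa\to\psi_0$ in $C^2_{loc}$ as $\kappa\to0$. So we can fix $\kappa>0$ such that $f(h_0)\ge\kappa h_0$ and such that $\psi:=\psi_\kappa$ vanishes at some $z_0>0$, with $\psi'<0$ in $(0,z_0]$.

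Let $R_1:=(N-1)/\kappa$. Define $\Psi(y)$ as $h_0$ for $|y|\le R_1$, as $\psi(|y|-R_1)$ for $R_1\le|y|\le R_1+z_0$, and as $0$ elsewhere. This function is of class $C^1$ across the inner sphere and has a convex corner on the outer one. In the annulus,
\[
\Delta\Psi+f(\Psi)-\kappa\Psi=\Big(2\kappa-\frac{N-1}{|y|}\Big)|\nabla\Psi|.
\]
Therefore $\Delta\Psi+f(\Psi)-\kappa\Psi\ge\kappa|\nabla\Psi|$ in $\R^N$, in the sense of distributions.

Each point $y$ of $G:=\{\dist(\cdot,S)\le r/2\}$ is joined to $0$ by a path in $G$ of length at most $2D$. Let $\gamma(t)$ run along this path, from $\gamma(0)=0$ and with speed at most $4D$, in such a way that $\gamma(t)=y$ for $t\ge1/2$. Take $M$ so large that
\[
\kappa M\ge1,\qquad\kappa\sqrt M\ge4D,\qquad R_1+z_0<r\sqrt M/2.
\]
Then $w(t,x):=\Psi(\sqrt M(x-\gamma(t)))$ is supported in the set where $g_\A=M$, and
\[
\partial_tw\le\kappa M|\nabla\Psi|\le\Delta w+Mf(w)-w.
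\]
By \eqref{weak}, $w$ is a weak subsolution of \eqref{eq}. Also $w(0,\cdot)\le h_0\1_{B_r}\le u(0,\cdot)$. Hence $u\ge w$ and, since $y$ was arbitrary, $u\ge h_0$ in $[1/2,+\infty)\times G$.

\medskip
\noindent{\it Step 2: from $h_0$ to $h$.} Fix $y\in S$ and $t_*\ge1$. In the cylinder $[t_*-1/2,t_*]\times\overline{B_{r/2}(y)}$ we have $u\ge h_0$. The function
\[
\phi(t,x):=h-(h-h_0)\Big(2(t_*-t)+\frac{4|x-y|^2}{r^2}\Big)
\]
is at most $h_0$ on its parabolic boundary. At a negative minimum of $u-\phi$ we would have $h_0\le u\le h$, and so
\[
0\ge(\partial_t-\Delta)(u-\phi)\ge M\min_{[h_0,h]}f-3-\frac{8N}{r^2}.
\]
This is impossible if $M$ is large enough. Thus $u(t_*,y)\ge\phi(t_*,y)=h$.
\end{proof}

\begin{lemma}\label{lem:and}
If $k\in\A$ and if the cells $k-\ee_1$ and $k-\ee_2$ are lit at time $s>0$, then the cell $k$ is lit at time $s+\tau_1$.
\end{lemma}

\begin{proof}
Take $k=0$. Then $u\ge h$ on the balls $\overline{B_1(\pm d\ee_3)}$ for $t\ge s$, and $\partial_tu\ge\Delta u-\e u$ everywhere by \eqref{weak}. The function $he^{-\e(t-s)}(\Phi-e^{(t-s)\Delta}\Phi)$ solves the corresponding linear equation outside the two balls. It is at most $h$ on them and vanishes at $t=s$. So it lies below $u$, and \eqref{two} gives $u(s+\tau_0,\cdot)\ge h_0$ in $B_r$. We conclude with Lemma~\ref{lem:wire}.
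\end{proof}

\begin{proposition}\label{pro:fast}
Let $k\in\Z^N$ and let $p\ge0$ be an integer. Assume that $\A$ contains the triangle
\[
\big\{j=k-i_1\ee_1-i_2\ee_2\ :\ i_1,i_2\in\Z,\ \ i_1,i_2\ge0,\ \ i_1+i_2\le p\big\},
\]
and that $u_0=1$ in $B_1(Dj)$ for every site $j$ of its base $\{i_1+i_2=p\}$. Then, with $v$ as in~\eqref{v},
\[
u(t,x)\ge v\big(t/2,x-Dk-q\big)\quad\text{for all }t\ge2(p+1)\tau_1,\ x\in\R^N.
\]
\end{proposition}

\begin{proof}
The cells of the base are lit at time $1\le\tau_1$, by Lemma~\ref{lem:wire}. Applying Lemma~\ref{lem:and} row by row, we find that the cell $k$ is lit at time $(p+1)\tau_1\le t/2$. In particular $u(t/2,\cdot)\ge h$ on its igniter. Since $g_\A f\ge0$, the comparison principle ends the proof.
\end{proof}

\subsection{The slow regime}\label{sec43}

The next result is the main estimate of the paper. The speed $c=D/\tau$ that appears in it was fixed before $M$.

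\begin{proposition}\label{pro:slow}
Let $J$ be a nonempty subset of $\{1,2\}$. If $J=\{1,2\}$, assume that $\A$ contains no site $k$ with $k_1=k_2$. If $u_0=0$ in $\{x:x_i>0\text{ for all }i\in J\}$, then
\begin{equation}\label{slow}
u(t,x)\le E(t,x):=\sum_{i\in J}e^{-(x_i-ct-D-b)}\quad\text{for all }t>0,\ x\in\R^N.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mu(k):=\min_{i\in J}k_i$. The assumption on $\A$ ensures that
\begin{equation}\label{parent}
\mu(k-\ee_1)=\mu(k)\quad\text{or}\quad\mu(k-\ee_2)=\mu(k)\qquad\text{for every }k\in\A.
\end{equation}
A cell $k\in\A$ is called {\em dormant} at time $t>0$ if $t\le\tau\mu(k)$, and {\em released} otherwise. We will show that dormant cells stay below the ignition temperature. Let $T$ be the supremum of the times $T'>0$ such that, for every $t\in(0,T']$,
\begin{equation}\label{cold}
u(t,\cdot)\le\theta\ \text{ in }K_k\quad\text{for every cell $k$ that is dormant at time $t$.}
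\end{equation}
A dormant cell has $\mu(k)\ge1$, so by \eqref{box} the set $K_k$ is at distance at least $1$ from the support of $u_0$. Since $u(t,\cdot)\le e^{Lt}e^{t\Delta}u_0$, with $L$ as in Lemma~\ref{lem:trunc}, it follows that $T>0$.

\medskip
\noindent{\it Step 1: the bound \eqref{slow} holds for $t<T$.} If $j$ is released at time $t$, then $Dj_i<ct$ for some $i\in J$. By \eqref{box}, the set $K_j$ does not meet the retracting region
\[
\Sigma_t:=\{x:x_i>ct+D+b\ \text{ for all }i\in J\}.
\]
On the dormant cells $f(u)=0$, by \eqref{cold}. Hence $\partial_tu\le\Delta u+\e u$ for $0<t<T$ and $x\in\Sigma_t$. The function $E$ is a supersolution of this linear equation, because $c\ge2\ge1+\e$. Furthermore $E(t,\cdot)\ge1$ outside $\Sigma_t$, and $u_0=0$ in a neighbourhood of $\overline{\Sigma_0}$. The maximum principle gives $u\le E$ for $0<t<T$.

\medskip
\noindent{\it Step 2: the truncation window.} Fix $t\in(0,T)$, a cell $k$ that is dormant at time $t$, and a point $x_0\in K_k$. Set
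\[
Q:=Q_{D/4}(x_0),\qquad s:=\max(t-2\tau,0).
\]
For $x\in Q$ and $i\in J$ we have $x_i\ge D\mu(k)-b-D/4\ge D/2$. Thus, if $s=0$, the datum $u_0$ vanishes in a neighbourhood of $Q$. If $s>0$, then $cs=ct-2D\le D\mu(k)-2D$, and so
\[
x_i-cs-D-b\ge\tfrac34D-2b\ge\tfrac12D.
\]
In both cases $u$ is continuous in $[s,t]\times Q$ and, by Step~1,
\begin{equation}\label{start}
u(s,\cdot)\le2e^{-D/2}\quad\text{in }Q.
\end{equation}
Let $\mathcal R$ be the set of the cells $j$ that are released at time $t$ and satisfy $K_j\cap Q\ne\emptyset$. Note that $k\notin\mathcal R$. A cell that is dormant at time $t$ is dormant at all earlier times. Therefore
\begin{equation}\label{linear}
\partial_tu\le\Delta u+\e u\quad\text{in }(s,t]\times\Big(Q\setminus\bigcup_{j\in\mathcal R}K_j\Big).
\end{equation}

\medskip
\noindent{\it Step 3: the sources inside the window.} By Lemma~\ref{lem:geom}~$(ii)$, the set $\mathcal R$ has at most $2^N$ elements, and none of their igniters is near. We claim that at most one of their heaters is near. Indeed, the near heaters sit at a single vertex. If this vertex is $D(k+\ee_1)$ or $D(k+\ee_2)$, then one of its two heaters belongs to $k$. If it is $Dk$, then its heaters belong to $k-\ee_1$ and $k-\ee_2$, and by \eqref{parent} one of these cells is dormant or does not belong to $\A$. This proves the claim. Let $y_*$ be the center of the near heater of $\mathcal R$, if there is one.

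The wires are handled by means of the potential
\[
V(x):=\int_\Gamma|x-y|^{2-N}\,d\mathcal H^1(y),
\]
which is harmonic outside $\Gamma$. Integrating along an arc of unit length that starts at a point of $\Gamma$ closest to $x$, we get $V(x)\ge\int_0^1(\dist(x,\Gamma)+\sigma)^{2-N}d\sigma$. Hence $V$ is continuous with values in $(0,+\infty]$, and $V\ge m_r$ where $\dist(\cdot,\Gamma)\le2r$. Define
\[
W(x):=\Big(\frac{1+2r}{|x-y_*|}\Big)^{N-2}+\frac1{m_r}\sum_{j\in\mathcal R}V(x-Dj),
\]
the first term being omitted if $y_*$ does not exist. Then $W\ge1$ in $Q\cap\bigcup_{j\in\mathcal R}K_j$, and $W$ is harmonic outside $\bigcup_{j\in\mathcal R}K_j$.

By Lemma~\ref{lem:geom}~$(i)$, we have $|x_0-y_*|\ge d-2r$, and $x_0$ is at distance at least $(d-1)/2$ from the wires of $\mathcal R$. Each wire has length $2(D+d)$. Recalling \eqref{defw}, we obtain
\begin{equation}\label{Wx0}
W(x_0)\le w_r.
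\end{equation}

\medskip
\noindent{\it Step 4: the sources outside the window.} In $[s,t]\times Q$, consider the continuous function
\[
z(t',x):=u(t',x)-e^{\e(t'-s)}\big(\min(W(x),1)+2e^{-D/2}\big).
\]
It satisfies $z\le1$, and $z(s,\cdot)\le0$ by \eqref{start}. Where $z>0$ we have $W<1$, so the point $x$ lies outside $\bigcup_{j\in\mathcal R}K_j$. There, \eqref{linear} gives $\partial_tz\le\Delta z+\e z\le\Delta z+z$. Lemma~\ref{lem:retract}, with $L=1$, $R=D/4$ and $t-s\le2\tau$, yields
\[
z(t,x_0)\le2Ne^{4\tau-D/4}.
\]
Together with \eqref{Wx0} and \eqref{defr}, this shows that $u(t,x_0)\le\theta_1$.

\medskip
\noindent{\it Step 5: conclusion.} We have proved that \eqref{cold} holds for all $t<T$ with $\theta$ replaced by the smaller constant $\theta_1$. Suppose that $T<+\infty$. By parabolic estimates, $u$ is uniformly continuous in $[T/2,+\infty)\times\R^N$. Since the family of dormant cells shrinks with time, \eqref{cold} persists on an interval $(0,T']$ with $T'>T$. This contradicts the definition of $T$. Hence $T=+\infty$, and Step~1 gives \eqref{slow}.
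\end{proof}

\subsection{Proof of Proposition~\ref{pro:periodic}}\label{sec44}

Take $\A=\Z^N$ and $c_1:=4\sqrt2\,c$. The statement on $u_{\ee_i}$ follows from Proposition~\ref{pro:slow} with $J=\{i\}$.

Now let $x\cdot\nu\le\Lambda c_1t$, and let $k_i$ be the integer part of $x_i/D$ for $1\le i\le N$. Then $k_1+k_2\le8\Lambda t/\tau$. With $p:=\max(k_1+k_2+1,0)$, the sites $j$ of the base of the triangle in Proposition~\ref{pro:fast} satisfy $j_1+j_2\le-1$, so that $B_1(Dj)\subset\{y\cdot\nu\le0\}$. Moreover $(p+1)\tau_1\le2t/5+2\tau_1\le t/2$ for large $t$. Thus $u_\nu(t,x)\ge v(t/2,x-Dk-q)$. Since $x-Dk-q$ is bounded, the conclusion follows from \eqref{v}.\hfill$\Box$


\section{The random medium: proofs of Theorems~\ref{thm:main} and~\ref{thm:general}}\label{sec:random}

\subsection{A random set of cells}\label{sec51}

Let $\ell_1:=2$ and $\ell_{n+1}:=\ell_n^{4N+1}$. For $k\in\Z^N$, set $\pi_n(k):=k_3$ if $n$ is odd and $\pi_n(k):=k_1-k_2$ if $n$ is even. Define
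\[
P_n:=\big\{k\in\Z^N:|k|_\infty\le2\ell_n^4,\ \pi_n(k)=0\big\}.
\]
Let $\zeta=(\zeta_j)_{j\in\Z^N}$ be independent random variables with values in $\{0,1,2,\dots\}$ and common law
\[
\P(\zeta_j=n)=\ell_n^{-4(N-1)-1}\quad\text{for }n\ge1,
\]
the remaining mass being carried by $0$. If $\zeta_j=n\ge1$, we call $j+P_n$ a {\em plate of rank~$n$}. We let $\A=\A(\zeta)$ be the set of the sites $k$ for which the largest rank of a plate containing $k$ exists and is odd. Since $P_n$ has $(4\ell_n^4+1)^{N-1}$ elements,
\begin{equation}\label{cover}
\P\big(k\text{ belongs to a plate of rank}>n\big)\le\sum_{m>n}\frac{5^{N-1}}{\ell_m}\le\frac{2\cdot5^{N-1}}{\ell_{n+1}}.
\end{equation}

\begin{lemma}\label{lem:plates}
Almost surely, for every large $n$ there is an integer $i_n$ with $|i_n|\le\ell_n^2$ such that the set
\[
\big\{k\in\Z^N:|k|_\infty\le\ell_n^4,\ \pi_n(k)=i_n\big\}
\]
is contained in $\A$ if $n$ is odd, and is disjoint from $\A$ if $n$ is even.
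\end{lemma}

\begin{proof}
There are at least $\ell_n^{4(N-1)+2}$ sites $j$ with $|j|_\infty\le\ell_n^4$ and $|\pi_n(j)|\le\ell_n^2$. The probability that none of them has $\zeta_j=n$ is at most $e^{-\ell_n}$. By \eqref{cover}, the probability that a plate of rank larger than $n$ meets $\{|k|_\infty\le\ell_n^4\}$ is at most $C\ell_n^{4N}/\ell_{n+1}=C/\ell_n$, where $C$ depends only on $N$. By the Borel-Cantelli lemma, almost surely neither event occurs for large $n$. For such $n$, take one of the above sites $j$ with $\zeta_j=n$, and put $i_n:=\pi_n(j)$. The set in the statement is contained in $j+P_n$ and meets no plate of higher rank.
\end{proof}

Let $Y$ be uniformly distributed in $[0,D)^N$ and independent of $\zeta$. With $\omega=(\zeta,Y)$, we define
\begin{equation}\label{grandom}
g(x,\omega):=g_{\A(\zeta)}(x+Y).
\end{equation}
For $y\in\R^N$, write $Y+y=Dj+Y'$ with $j\in\Z^N$ and $Y'\in[0,D)^N$, and set $T_y\omega:=(\zeta_{\cdot+j},Y')$. These maps form a measure-preserving group. Since $\A(\zeta_{\cdot+j})=\A(\zeta)-j$, we have $g(x+y,\omega)=g(x,T_y\omega)$. An invariant event does not depend on $Y$ and is invariant under the shifts of the i.i.d.\ field $\zeta$, so its probability is $0$ or $1$. Thus $g$ is a smooth stationary ergodic coefficient.

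\begin{remark}\label{rem:mix}{\rm
The field $\1_\A$ is a translation-equivariant function of an i.i.d.\ field, so it is mixing. Its correlations even decay algebraically. Indeed, let $4\ell_n^4<|k|_\infty\le4\ell_{n+1}^4$. Ignoring the plates of rank larger than $n$ makes $\1_\A(0)$ and $\1_\A(k)$ independent, and by \eqref{cover} it changes them with probability $O(1/\ell_{n+1})$. Their covariance is therefore $O(|k|^{-1/4})$.}
\end{remark}

\subsection{Proof of Theorem~\ref{thm:general}}\label{sec52}

We consider \eqref{eq} with the coefficient \eqref{grandom}.

\medskip
\noindent{\it Step 1: choice of the constants.} Let $L$ be as in Lemma~\ref{lem:trunc}, and set
\[
t_n:=\ell_n^3,\qquad c_1:=4\sqrt2\,c,\qquad\beta:=(4\Lambda+2)c+L+3,\qquad\delta:=\frac{c}{2\beta\sqrt N}.
\]
Let $\mathcal O$ be the set of the points $x$ such that
\begin{equation}\label{defO}
|x-\sigma(\ee_1+\ee_2)|<\min(c,c_0/4)\quad\text{for some }\sigma\in[4c,4\Lambda c].
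\end{equation}
This is an open neighbourhood of $\{s\nu:c_1\le s\le\Lambda c_1\}$. For $t\ge1$ and $x\in\mathcal O$,
\begin{equation}\label{cube}
Q_{(L+2)t+1}(tx)\subset Q_{\beta t}(0)\qquad\text{and}\qquad\delta|y|\le\frac{ct}2\ \text{ for all }y\in Q_{\beta t}(0).
\end{equation}

Fix $\omega$ for which the conclusion of Lemma~\ref{lem:plates} holds. A translation by $Y$ preserves \eqref{data}, up to a change of $R_0$, and does not affect the locally uniform limits in the theorem. So we may assume that $g=g_\A$, and we will prove that the limits are uniform in $\mathcal O$. Below, $n$ is large, $t=t_n$, and all the terms $o(t)$ are uniform in $x\in\mathcal O$. Note that $i_n=o(t)$ and $t=o(\ell_n^4)$.

\medskip
\noindent{\it Step 2: the even scales.} Let $n$ be even. We truncate the datum and keep only one cut in the medium, by setting
\[
\tilde u_0:=u_0\1_{Q_{\beta t}(0)},\qquad\tilde\A:=\{k\in\Z^N:k_1-k_2\ne i_n\}.
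\]
Let $\tilde u$ solve \eqref{eq} with the coefficient $g_{\tilde\A}$ and the datum $\tilde u_0$. Every $k$ for which $K_k$ meets $Q_{\beta t}(0)$ satisfies $|k|_\infty\le\ell_n^4$. So Lemma~\ref{lem:plates} gives $g_\A\le g_{\tilde\A}$ in this cube. By \eqref{cube} and Lemma~\ref{lem:trunc} with $R=(L+2)t$,
\begin{equation}\label{approx}
u(t,tx)\le\tilde u(t,tx)+2Ne^{-t}\quad\text{for }x\in\mathcal O.
\end{equation}

If $\tilde u_0(y)>0$, then \eqref{data} and \eqref{cube} give
\[
\min(y_1,y_2)\le\frac{y\cdot\nu}{\sqrt2}\le\frac{ct/2+R_0}{\sqrt2}\le\frac{ct}2.
\]
Let $k^0:=(\lceil t/\tau\rceil+i_n)\ee_1+\lceil t/\tau\rceil\ee_2$. Then $Dk^0_i=ct+o(t)$ for $i=1,2$, so $\tilde u_0$ vanishes in $\{y_1>Dk_1^0,\ y_2>Dk_2^0\}$. In addition, $\tilde\A-k^0$ contains no site with $k_1=k_2$. Proposition~\ref{pro:slow} with $J=\{1,2\}$ thus applies to $\tilde u(\cdot,\cdot+Dk^0)$. Since $x_1,x_2\ge3c$ in $\mathcal O$, it yields
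\[
\tilde u(t,tx)\le\sum_{i=1}^2e^{-(tx_i-Dk_i^0-ct-D-b)}\le2e^{-ct+o(t)}.
\]
By \eqref{approx}, $u(t_n,t_nx)\to0$ uniformly in $\mathcal O$ along even $n$.

\medskip
\noindent{\it Step 3: the odd scales.} Let $n$ be odd, let $x\in\mathcal O$, and let $\sigma$ be as in \eqref{defO}. Define
\[
m:=\lfloor\sigma t/D\rfloor\le4\Lambda t/\tau,\qquad m':=\lceil t/\tau\rceil,\qquad k:=m\ee_1+m\ee_2+i_n\ee_3,\qquad p:=2m+m'.
\]
The sites $j$ of the triangle in Proposition~\ref{pro:fast} satisfy $j_3=i_n$ and $D|j|_\infty\le(4\Lambda+1)ct+o(t)$. Hence they belong to $\A$ by Lemma~\ref{lem:plates}, and $B_1(Dj)\subset Q_{\beta t}(0)$. On the base we have $j_1+j_2=-m'$. For such a site and for $y\in B_1(Dj)$, we deduce from \eqref{cube} that
\[
y\cdot\nu\le-\frac{ct}{\sqrt2}+1\le-\frac{ct}2-R_0\le-\delta|y|-R_0,
\]
so that $u_0(y)=1$. Finally, by the choice of $\tau$,
\[
(p+1)\tau_1\le\frac{8\Lambda+1}{20\Lambda}\,t+2\tau_1\le\frac t2.
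\]
Proposition~\ref{pro:fast} now gives $u(t,tx)\ge v(t/2,tx-Dk-q)$, where
\[
|tx-Dk-q|\le\frac{c_0t}4+o(t)\le\frac{c_0t}2.
\]
By \eqref{v}, $u(t_n,t_nx)\to1$ uniformly in $\mathcal O$ along odd $n$.\hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec53}

Apply Theorem~\ref{thm:general} with $f_0=f$ and $\Lambda=2$. Set $a:=1+g$ and $\mathcal E:=\{e\in\Sph:|e-\nu|<\delta\}$. For $e\in\mathcal E$, the datum $\1_{\{x\cdot e\le0\}}$ satisfies \eqref{data} with $R_0=0$. This gives the almost sure statement. Since the times $t_n$ are deterministic, the statement on expectations follows by dominated convergence, and it excludes convergence in probability. Finally, \eqref{speed} would force $u_e(t,tx)$ to converge for every $x$ outside a hyperplane, and the open set $\mathcal O$ is not contained in a hyperplane.\hfill$\Box$


\section{Extensions and open questions}\label{sec:open}

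\subsubsection*{Bounded initial sets}

Homogenization is often stated for the data $\1_{U/\eta}$, where $U$ is a bounded open set and $\eta\to0^+$. It fails in this form too. Let $U$ be of class $C^1$, with $0\in\partial U$ and with outer normal $\nu$ at that point, and let $u^\eta$ be the solution with datum $\1_{U/\eta}$. At time $t_n$, the estimates of Section~\ref{sec52} use \eqref{data} only in the cube $Q_{\beta t_n}(0)$, and they depend on $u_0$ only through $R_0$. If $T>0$ is small and $\eta_n:=T/t_n$, then $\1_{U/\eta_n}$ satisfies \eqref{data} with $R_0=0$ in the cube of twice that size. Consequently, almost surely, $u^{\eta_n}(T/\eta_n,x/\eta_n)$ tends to $0$ along even $n$ and to $1$ along odd $n$, for every $x\in T\mathcal O$.

\subsubsection*{Open questions}

We have not settled the case $N=2$. Our medium contains two-dimensional layers of cells that occupy a vanishing fraction of the volume, and this needs a third dimension. In the plane, a thin fast structure has small cross-sections, so it should be as easy to ignite from a large ball as from a half-plane. This heuristic suggests the following.

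\begin{conjecture}
If $N=2$ and $f$ is nonincreasing near $1$, then \eqref{comb} has deterministic front speeds in all directions, for every smooth stationary ergodic coefficient $a\ge1$.
\end{conjecture}

A gap also remains between the finite range of dependence assumed in \cite{ZZ1} and the algebraic decay of Remark~\ref{rem:mix}. Which rate of decorrelation restores homogenization?

Lastly, the ratio $\sup a/\inf a$ is very large in our example. Does Theorem~\ref{thm:main} remain true with coefficients that are uniformly close to a constant?


\end{document}
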